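\documentclass[a4paper,12pt]{article}

\usepackage[intlimits]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{cite}

\newcommand{\pr}{\partial}
\newcommand{\dom}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\text{d}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title{Uniqueness in the inverse boundary value problem for the two-dimensional $p$-Laplace equation with measurable coefficients and local data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $p\in(1,2)\cup(2,\infty)$, a bounded, uniformly positive, measurable weight in the planar $p$-Laplace equation is determined by measurements on an arbitrarily small arc of the boundary. More generally, such measurements determine a compact oriented surface with a measurable metric, up to isometry. The equation is never linearized. We construct instead solutions whose gradients are very large on one prescribed set and very small on another. For perturbations of these solutions the first set acts as a perfect conductor if $p>2$ and as an insulator if $p<2$, and this allows us to concentrate the energy at any interior point.
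\end{abstract}

\section{Introduction}

Fix $p\in(1,2)\cup(2,\infty)$ and let $\dom\subset\R^2$ be a bounded connected open set with smooth boundary. By a \emph{weight} we mean a positive measurable function $\gamma$ with $\gamma,1/\gamma\in L^\infty(\dom)$. For real $f\in W^{1-1/p,p}(\pr\dom)$, the problem
\begin{equation}\label{eq}
\left\{\begin{array}{l}\nabla\cdot(\gamma|\nabla u|^{p-2}\nabla u)=0,\\[5pt] u|_{\pr\dom}=f,\end{array}\right.
\end{equation}
has exactly one solution $u_f\in W^{1,p}(\dom)$, namely the minimizer of $\int_\dom\gamma|\nabla u|^p\dd x$ among functions with trace $f$. The Dirichlet-to-Neumann map is given in weak form by
\begin{equation}
\langle\Lambda_\gamma f,h|_{\pr\dom}\rangle=\int_\dom\gamma|\nabla u_f|^{p-2}\nabla u_f\cdot\nabla h\dd x,\qquad h\in W^{1,p}(\dom).
\end{equation}

For $p=2$, the question of whether $\Lambda_\gamma$ determines $\gamma$ is due to Calder\'on \cite{Ca}. In the plane it was answered by Nachman \cite{Na} for weights with two derivatives and by Astala and P\"aiv\"arinta \cite{AsPa} for all weights. Measurable anisotropic coefficients are treated in \cite{AsLaPa}, and Harrach \cite{Ha} has recently extended \cite{AsPa} to local data. Our first result answers the question for all the other values of $p$.

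\begin{thm}\label{thm-main-1}
Let $\gamma,\tilde\gamma$ be weights on $\dom$ and let $\Gamma\subset\pr\dom$ be a nonempty open arc. If $\langle\Lambda_\gamma f,f\rangle=\langle\Lambda_{\tilde\gamma}f,f\rangle$ for all $f\in C_c^\infty(\Gamma)$, then $\gamma=\tilde\gamma$ almost everywhere.
\end{thm}

We will deduce this from an anisotropic statement, in which the domain is also unknown. Let $M$ be a compact, connected, oriented, smooth surface with boundary. A \emph{measurable metric} on $M$ is a measurable symmetric $2$-tensor $g$ that lies between two smooth Riemannian metrics. Let $E_g(f)$ be the minimum of $\int_M|du|_g^p\dd V_g$ over all $u\in W^{1,p}(M)$ with trace $f$, let $u_f$ be the minimizer, and put
\begin{equation}
\langle\Lambda_g f,h|_{\pr M}\rangle=\int_M|du_f|_g^{p-2}\langle du_f,dh\rangle_g\dd V_g .
\end{equation}
Then $E_g(f)=\langle\Lambda_gf,f\rangle$. Problem \eqref{eq} corresponds to $g=\gamma^{2/(2-p)}|dx|^2$.

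\begin{thm}\label{thm-main-2}
Let $(M,g)$, $(\tilde M,\tilde g)$ be two such surfaces with measurable metrics, whose boundaries have a nonempty smooth open arc $\Gamma$ in common. If $\langle\Lambda_g f,f\rangle=\langle\Lambda_{\tilde g}f,f\rangle$ for all $f\in C_c^\infty(\Gamma)$, then there is a bi-Lipschitz homeomorphism $\Phi:M\to\tilde M$ such that $\Phi|_\Gamma=Id$ and $\Phi^*\tilde g=g$ almost everywhere.
\end{thm}

\noindent Any such $\Phi$ preserves the data, so the conclusion cannot be strengthened.

Work on the inverse problem for \eqref{eq} began with the boundary determination results of \cite{SaZh}, \cite{Br}, and continued with the detection of inclusions, for example in \cite{BrKaSa}, \cite{BrIlKa}. Interior uniqueness in the plane was proved for ordered Lipschitz weights in \cite{GuKaSa}, and for arbitrary smooth weights by C\^arstea and Feizmohammadi \cite{CarFe}, who also treated a class of real-analytic weights in dimensions $n\geq3$. C\^arstea, Kar, and Mishra \cite{CarKaMi} extended the planar theorem to smooth metrics on surfaces. The two-dimensional results of \cite{CarFe}, \cite{CarKaMi} are the ones closest to ours. Both require smooth coefficients and data on the whole boundary, and Theorems \ref{thm-main-1} and \ref{thm-main-2} remove these two assumptions.

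For $n\geq3$, following the rigidity result of \cite{LiLi}, uniqueness for smooth weights was obtained by Qiu, Xu, Zhao, and Zhou \cite{QXZZ}, and in a preprint of Colbrook that is cited there. Our method is two-dimensional, and we do not settle the case of measurable weights for $n\geq3$. For $p=2$ and $n=3$ a counterexample is given in \cite{OAI}.

The proofs in \cite{CarFe}, \cite{CarKaMi}, \cite{QXZZ} linearize the equation at a solution whose gradient is bounded above and away from zero. For measurable coefficients such solutions are not available. We work instead with the exact remainder
\begin{equation}\label{eq-bregman}
\mathcal B_g(f,\beta)=E_g(f+\beta)-E_g(f)-p\langle\Lambda_gf,\beta\rangle=\min_{h|_{\pr M}=\beta}\int_M b(du_f,dh)\dd V_g,
\end{equation}
where $b(\xi,\eta)=|\xi+\eta|^p-|\xi|^p-p|\xi|^{p-2}\langle\xi,\eta\rangle$, with norms taken in $g$. We have the elementary inequalities
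\begin{equation}\label{eq-b}
b(\xi,\eta)\asymp(|\xi|+|\eta|)^{p-2}|\eta|^2,\qquad \big|b(\xi,\eta)-|\eta|^p\big|\leq\theta|\eta|^p+C_\theta|\xi|^p\quad(\theta>0).
\end{equation}
Where $du_f$ is very small, the perturbation $h$ thus sees the original medium. Where $du_f$ is very large, it sees a perfect conductor if $p>2$ and an insulator if $p<2$. We will show that these two regions can be prescribed almost at will, for both metrics at once. A narrow gap between two conductors, or between two insulators, then measures the metric at a point.

Related effects have been used before. In \cite{CoFaPiPrTa}, perfect conductors and insulators arise as large data limits in a body made of materials with different growth exponents. Rapidly growing $p$-harmonic functions, and the weight they produce in the linearized equation, appear in the recent work \cite{Runge} on Runge approximation. We also rely on the exponential solutions of Wolff \cite{Wo}, on Reshetnyak's approach to openness and discreteness \cite{Re}, and on the monotonicity argument from Tartar's method of oscillating test functions \cite{Ta}. Our Proposition \ref{prop-limit} can be viewed as a nonlinear counterpart of the subexponential growth estimates of \cite{AsPa}.

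When the whole boundary is accessible, nothing has to be assumed about the domain. For a bounded open set $\dom\subset\R^2$, let $E_\gamma(f)$ be the minimum of $\int_\dom\gamma|\nabla u|^p\dd x$ over $u\in f+W^{1,p}_0(\dom)$.

\begin{cor}
Let $\gamma,\tilde\gamma$ be weights on any bounded open set $\dom\subset\R^2$. If $E_\gamma(f)=E_{\tilde\gamma}(f)$ for all $f\in C_c^\infty(\R^2)$, then $\gamma=\tilde\gamma$ almost everywhere.
\end{cor}
\begin{proof}
Extend both weights by $1$ to a disc $D\supset\bar\dom$. By continuity, $E_\gamma(u)=E_{\tilde\gamma}(u)$ for all $u\in W^{1,p}(D)$. The energy in $D$ of a boundary value $f$ is the minimum of $E_\gamma(u)+\int_{D\setminus\dom}|\nabla u|^p\dd x$ over $u|_{\pr D}=f$, so it is the same for the two weights. Now apply Theorem \ref{thm-main-1} in $D$.
\end{proof}

In section \ref{sec_limit} we show that the normalized logarithms of high frequency solutions converge to harmonic functions. In section \ref{sec_common} we use the Borsuk--Ulam theorem to produce such solutions for both metrics simultaneously. This gives the conformal structure, as well as the conductors and insulators described above. Theorem \ref{thm-main-2} is proved in section \ref{sec_surface} and Theorem \ref{thm-main-1} in section \ref{sec_plane}.

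\section{High frequency limits for the $p$-Laplace equation}\label{sec_limit}

Let $q=p/(p-1)$, $m=\min(p,q)>1$, $J(\xi)=|\xi|^{p-2}\xi$, and $\xi^\perp=(-\xi_2,\xi_1)$. In this section $S$ is a closed, connected, oriented, smooth surface with a measurable metric $g$, whose Hodge star is $*$. Coordinates are smooth and oriented unless we call them holomorphic.

By the measurable Riemann mapping theorem, $S$ has a complex structure whose charts are quasiconformal and make $g$ a multiple of the Euclidean metric almost everywhere. Quasiconformal maps preserve null sets and $W^{1,2}_{loc}$, obey the chain rule, and are differentiable with positive Jacobian almost everywhere (see \cite[Chapters 3 and 5]{AsIwMa}). It follows that the $W^{1,2}_{loc}$ solutions of $d*d\rho=0$ are the harmonic functions of this Riemann surface.

By a \emph{pair} on an open set $V\subset S$ we mean a map $F=(u,v)\in W^{1,p}_{loc}\times W^{1,q}_{loc}$ such that
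\begin{equation}
dv=|du|_g^{p-2}*du.
\end{equation}
Thus $u$ solves the $p$-Laplace equation of $g$, and $v$ is its stream function, as in \cite{AlSi}. Since $du=-|dv|_g^{q-2}*dv$, the function $v$ solves the $q$-Laplace equation. In particular both functions are continuous, with interior H\"older norms controlled by their Sobolev norms (see \cite[Chapters 3 and 6]{HeKiMa}). Note that $du\wedge dv=|du|_g^p\dd V_g$.

When $F$ is mollified, $du\wedge dv$ converges in $L^1_{loc}$. The usual identities for Jacobians therefore hold for pairs. In particular, if $B\Subset V$ is a coordinate disc and $\chi$ is continuous, with compact support in the component of $\R^2\setminus F(\pr B)$ that contains $w$, then
\begin{equation}\label{eq-degree}
\int_B\chi(F)\,du\wedge dv=\deg(F,B,w)\int_{\R^2}\chi .
\end{equation}
We say that $F$ has \emph{valence at most $N$} on $V$ if
\begin{equation}\label{eq-valence}
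\int_V\chi(F)\,du\wedge dv\leq N\int_{\R^2}\chi
\end{equation}
for all $0\leq\chi\in C_c^\infty(\R^2)$, or equivalently for all Borel functions $\chi\geq0$.

We will use Wolff's solution (\cite{Wo}; see also \cite{SaZh}, \cite{QXZZ}) as a substitute for the complex exponential. Let $\Theta_t(w)=(e^tw_1,e^{(p-1)t}w_2)$. These dilations take pairs to pairs and preserve \eqref{eq-valence}. Define $\alpha=\alpha(y_2)$ by $\alpha'=(p-1)/(1+(p-2)\sin^2\alpha)$, $\alpha(0)=0$, and let
\begin{equation}
W(y)=\Theta_{t(y)}\left(\cos\alpha,\frac{\sin\alpha}{p-1}\right),\qquad t(y)=y_1+\frac{p-2}{2(p-1)}\sin^2\alpha.
\end{equation}
Differentiating, we find $\nabla W_1=e^{t(y)}(\cos\alpha,-\sin\alpha)$ and $\nabla W_2=J(\nabla W_1)^\perp$, so $\det DW=|\nabla W_1|^p>0$. The angle $\alpha$ increases by $2\pi$ when $y_2$ increases by $\tau=\pi q$, and the ellipse $(\cos\alpha,\sin\alpha/(p-1))$ meets each orbit of $\Theta$ in $\R^2\setminus\{0\}$ exactly once. Hence $W$ is a diffeomorphism from $\R\times(\R/\tau\Z)$ onto $\R^2\setminus\{0\}$.

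Let $L=(L_1,L_2)$ be its inverse, and put $L_1(0)=-\infty$. The function $L_1$ is even in $w_1$. From $L\circ\Theta_t=L+(t,0)$ we get
\begin{equation}\label{eq-L}
\begin{gathered}
|\pr_{w_1}L|\leq Ce^{-L_1},\qquad |\pr_{w_2}L|\leq Ce^{-(p-1)L_1},\\
|w_2\pr_{w_2}L|\leq C,\qquad \det DL\asymp e^{-pL_1}.
\end{gathered}
\end{equation}

Suppose now that $F_N=(u_N,v_N)$ is a pair of valence at most $2N$ on $V$. Away from its zeros we define
\begin{equation}
\varphi_N=(\rho_N,\vartheta_N)=\frac1N L(u_N,N^{2-p}v_N),\qquad \kappa_N=\frac{|du_N|_g}{Ne^{N\rho_N}} .
\end{equation}
The function $\vartheta_N$ is multivalued, but $d\vartheta_N$ is well defined. By \eqref{eq-L},
\begin{equation}\label{eq-pointwise}
|d\varphi_N|\leq C(\kappa_N+\kappa_N^{p-1}),\qquad d\rho_N\wedge d\vartheta_N\asymp\kappa_N^p\dd V_g .
\end{equation}
Inequality \eqref{eq-valence} is unchanged when $v$ is multiplied by a positive constant. Applying it to $\chi=\det DL\cdot\mathbf 1_{\{|L_1|<Nk\}}$, whose integral is $2\tau Nk$, we obtain
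\begin{equation}\label{eq-slab}
\int_{\{|\rho_N|<k\}}d\rho_N\wedge d\vartheta_N\leq4\tau k .
\end{equation}
Let $\rho_N^{(k)}$ be the truncation of $\rho_N$ to $[-k,k]$, where $k\geq1$. It is continuous and belongs to $W^{1,m}_{loc}(V)$, also across the zeros of $F_N$. By \eqref{eq-pointwise}, \eqref{eq-slab}, and H\"older's inequality, $\|d\rho_N^{(k)}\|_{L^1(V)}\leq Ck^{1/m}$. This has the following consequence.

\begin{itemize}
\item[(C)] Let $V'\Subset V$ be a connected smooth domain and $A\subset V'$ a closed coordinate annulus. Suppose that each of the sets $\{\rho_N\leq k_0\}$ and $\{\rho_N\geq-k_0\}$ meets $V'$ in measure at least $c_0>0$. Then $|\rho_N|<k$ on one of the concentric circles of $A$, where $k$ depends only on $p,g,V',A,k_0,c_0$.
\end{itemize}
Indeed, the Poincar\'e inequality gives $\|\rho_N^{(k)}\|_{W^{1,1}(V')}\leq C(k_0+k^{1/m})$. By Fubini's theorem there is a circle on which $\sup|\rho_N^{(k)}|\leq C'(k_0+k^{1/m})$, and this is less than $k$ when $k$ is large.

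\begin{prop}\label{prop-zeros}
A nonconstant pair $F$ of valence at most $2N$ on a connected open set is an open map. Its zeros are isolated, their local degrees are positive, and the sum of these degrees is at most $2N$.
\end{prop}
\begin{proof}
Since $F$ is continuous and not identically zero, (C) applies with some $k_0$, $c_0$. Each zero $x$ is therefore the center of arbitrarily small discs $B$ such that $0\notin F(\pr B)$. In particular $F$ is not constant near $x$, so $du\neq0$ on a subset of positive measure of every neighborhood of $x$. Using \eqref{eq-degree} with $\chi\geq0$ and $\chi(0)>0$, we get $\deg(F,B,0)\geq1$.

For finitely many disjoint discs of this kind, \eqref{eq-degree} and the valence bound show that the sum of the degrees is at most $2N$. So there are finitely many zeros. Finally, $F(B)$ contains a neighborhood of $0$, since the degree is not zero. The same argument applies to $F-w$ for every $w\in\R^2$, hence $F$ is open.
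\end{proof}

From now on zeros are counted with their local degrees. Since $F_N$ is open, $\rho_N$ has no local maxima, and it has no local minima other than the zeros of $F_N$.

\begin{prop}\label{prop-limit}
Let $Z\subset S$ be finite, let $V=S\setminus Z$, and let $B_0\Subset V$ be a disc. For a sequence $N\to\infty$, let $F_N$ be a nonconstant pair of valence at most $2N$ on a connected open set $V_N\subset S$. Suppose that, for large $N$, any given compact subset of $V$ lies in $V_N$ and contains no zeros of $F_N$. Suppose also that $0$ is a median of $\rho_N$ on $B_0$. Then the following hold along a subsequence.
\begin{enumerate}
\item[(i)] $\rho_N$ converges locally uniformly in $V$ to a harmonic function $\rho$.
\item[(ii)] In a holomorphic coordinate $z$ centered at $x\in Z$, the function $\rho-c_x\log|z|$ is harmonic across $x$, for some $c_x\in\R$. If a fixed small disc around $x$ lies in $V_N$ and contains $n_N$ zeros of $F_N$, then $c_x=\frac q2\lim n_N/N$.
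\item[(iii)] If $\rho$ is not constant, then the measure of $K\cap\{\kappa_N\leq1/N\}$ tends to zero for every compact $K\subset V$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: compactness.} By (C) and the maximum and minimum principles, $\rho_N$ is locally bounded in $V$, uniformly in $N$. By \eqref{eq-pointwise} and \eqref{eq-slab}, the functions $\sigma_N=1+\kappa_N+\kappa_N^{p-1}$ and the forms $d\varphi_N$ are bounded in $L^m_{loc}(V)$. On coordinate discs we fix branches of $\vartheta_N$ with bounded means. Passing to a subsequence, we may assume that, locally in $V$,
\begin{equation*}
\begin{gathered}
\varphi_N\rightharpoonup\varphi=(\rho,\vartheta)\text{ in }W^{1,m},\qquad\sigma_N\rightharpoonup\sigma\text{ in }L^m,\\
\mathbf 1_{\{\kappa_N\leq1/N\}}\overset{*}{\rightharpoonup}e\text{ in }L^\infty,\qquad d\rho_N\wedge d\vartheta_N\rightharpoonup\mu\text{ as measures},
\end{gathered}
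\end{equation*}
and that $\rho_N\to\rho$ almost everywhere. For concentric discs $B_r\subset B_t\subset B_{2r}\Subset V$ we have $\osc_{B_r}\rho_N\leq\int_{\pr B_t}|\nabla\rho_N|$ for almost every $t$. Averaging in $t$ and passing to the limit gives, for the essential oscillation,
\begin{equation}\label{eq-osc}
\osc_{B_r}\rho\leq\frac Cr\int_{B_{2r}}\sigma\dd x .
\end{equation}

\emph{Step 2: comparison with Wolff's solutions.} Let $x_0$ be a Lebesgue point of $g$, $\sigma$, $e$, and, in the $L^m$ sense, of $D\varphi$. After an affine change of coordinates, $x_0=0$ and $g(0)=I$. In these coordinates $\nabla v_N=\mathcal A(x,\nabla u_N)^\perp$, where
\begin{equation*}
\mathcal A(x,\xi)=\sqrt{\det g}\,(g^{-1}\xi\cdot\xi)^{(p-2)/2}g^{-1}\xi .
\end{equation*}
Fix $\zeta\in\C\setminus\{0\}$, which we also regard as a real $2\times2$ matrix. Constants may now depend on $\zeta$. Near $0$ define
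\begin{equation*}
\psi_N=\frac1NL\left(u_N,|N\zeta|^{2-p}v_N\right).
\end{equation*}
By \eqref{eq-L} we have $|D\psi_N|\leq C\sigma_N$, and we can choose the branch so that $|\psi_N-\varphi_N|\leq C/N$. Hence $\psi_N\rightharpoonup\varphi$ in $W^{1,m}$.

At a point $x$, put $y=N\psi_N(x)$, $\xi=\nabla u_N(x)/N$, and $\eta=\zeta^T\nabla W_1(y)$. Differentiating the identity $W(N\psi_N)=(u_N,|N\zeta|^{2-p}v_N)$, we see that the rows of $DW(y)D\psi_N$ are $\xi$ and $|\zeta|^{2-p}\mathcal A(x,\xi)^\perp$. The rows of $DW(y)\zeta$ are $\eta$ and $|\zeta|^{2-p}J(\eta)^\perp$. As $\det DW(y)=|\eta|^p/|\zeta|^p$, it follows that
\begin{equation}
\det(D\psi_N-\zeta)=\frac{|\zeta|^2}{|\eta|^p}\big(\mathcal A(x,\xi)-J(\eta)\big)\cdot(\xi-\eta).
\end{equation}
The quantity $(\mathcal A(x,\xi)-\mathcal A(x,\eta))\cdot(\xi-\eta)$ is nonnegative, and it is at least $c|\eta|^p$ when $|\xi|/|\eta|$ is small enough. We also have $|\mathcal A(x,\eta)-J(\eta)|\leq C|g(x)-I||\eta|^{p-1}$ and $|\xi|/|\eta|\asymp\kappa_N$. Therefore, for large $N$,
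\begin{equation}\label{eq-minty}
\det(D\psi_N-\zeta)\geq c\,\mathbf 1_{\{\kappa_N\leq1/N\}}-C|g-I|\sigma_N .
\end{equation}

Let $H_N=\psi_N-\zeta x$ and $H=\varphi-\zeta x$. For a test function $\chi\geq0$, mollification of $F_N$ justifies the identity $\int\chi\det DH_N\dd x=-\int H_N^1\,d\chi\wedge dH_N^2$. Here $H_N^1$ converges boundedly almost everywhere and $dH_N^2$ converges weakly in $L^m$. So \eqref{eq-minty} gives
\begin{equation}\label{eq-minty-limit}
-\int H^1d\chi\wedge dH^2\geq\int\chi\,\big(c\,e-C|g-I|\sigma\big)\dd x .
\end{equation}
Take $\chi(x)=r^{-2}\chi_0(x/r)$, with $\chi_0$ supported in the unit disc and of integral one, and let $r\to0$. The right side tends to $c\,e(0)$. On the left, let $\bar H_r$ be the mean of $H$ on $B_r$. The maps $(H(rx)-\bar H_r)/r$ converge to $DH(0)x$ in $W^{1,m}(B_1)$. Their first components are uniformly bounded by \eqref{eq-osc}, so they also converge in $L^{m/(m-1)}$. The left side of \eqref{eq-minty-limit} thus tends to $\det DH(0)$, and we have shown that
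\begin{equation}\label{eq-det}
\det(D\varphi(0)-\zeta)\geq c\,e(0)\geq0,\qquad c=c(\zeta)>0.
\end{equation}
Write $D\varphi(0)x=a_+x+a_-\bar x$. The left side of \eqref{eq-det} is $|a_+-\zeta|^2-|a_-|^2$. Letting $\zeta\to a_+$ gives $a_-=0$. If $a_+\neq0$, the choice $\zeta=a_+$ gives $e(0)=0$. In invariant terms,
\begin{equation}\label{eq-CR}
d\vartheta=*d\rho\ \text{ a.e. in }V,\qquad e=0\ \text{ a.e. on }\{d\rho\neq0\}.
\end{equation}

\emph{Step 3: proof of (i) and (iii).} The same passage to the limit, with $\varphi_N$ in place of $H_N$, gives $\int\chi\dd\mu=-\int\rho\,d\chi\wedge d\vartheta$. The same rescaling then shows that $d\rho\wedge d\vartheta$ is the absolutely continuous part of $\mu$. By \eqref{eq-CR},
\begin{equation}\label{eq-mu}
|d\rho|_g^2\dd V_g\leq\mu .
\end{equation}
Hence $\rho\in W^{1,2}_{loc}(V)$ and $d*d\rho=0$, so $\rho$ is harmonic. If it is not constant, then $d\rho\neq0$ almost everywhere, so $e=0$. This is (iii).

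The differences $r_N=\rho_N-\rho$ are locally bounded in $W^{1,m}$ and tend to zero locally in $L^m$. For $B_{2r}\Subset V$ we have
\begin{equation*}
\int_r^{2r}\sup_{\pr B_t}|r_N|^m\dd t\leq C_r\int_{B_{2r}}\left(|r_N|^m+|r_N|^{m-1}|\nabla r_N|\right)\dd x\to0 .
\end{equation*}
The maximum and minimum principles for $\rho_N$ now give $\limsup_N\sup_{B_r}|r_N|\leq\osc_{B_{2r}}\rho$. Since $\rho$ is continuous, (i) follows.

\emph{Step 4: proof of (ii).} By (i), \eqref{eq-slab}, and \eqref{eq-mu}, we have $\int_{\{|\rho|<k\}}|d\rho|_g^2\dd V_g\leq4\tau k$. This integral is conformally invariant. On a small holomorphic disc around $x\in Z$, the truncation $\rho^{(k)}$ therefore belongs to $W^{1,2}$, and its norm is $O(\sqrt k)$ because $\rho$ is bounded on the boundary circle. The embedding into $L^6$ shows that $\{|\rho|\geq k\}$ has area $O(k^{-3})$, so $\rho\in L^2$. A square integrable harmonic function on a punctured disc has no negative powers in its Laurent expansion, and so $\rho-c_x\log|z|$ is harmonic for some $c_x$.

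Finally, let $\chi$ be a cutoff which equals $1$ near $x$, has small support, and is radial in a smooth chart. On the circles in the support of $d\chi$ the map $F_N$ winds $n_N$ times around the origin, so $\vartheta_N$ increases by $\tau n_N/N$. Consequently
\begin{equation*}
2\pi c_x=-\int d\chi\wedge*d\rho=-\lim\int d\chi\wedge d\vartheta_N=\pi q\lim\frac{n_N}N.\qedhere
\end{equation*}
\end{proof}

\section{Constructing solutions for both metrics}\label{sec_common}

We now assume the hypotheses of Theorem \ref{thm-main-2}, and we orient $\tilde M$ so that the two surfaces induce the same orientation on $\Gamma$. A tilde marks the objects that belong to $\tilde g$. By continuity, $E_g(f)=E_{\tilde g}(f)$ for all $f\in W^{1-1/p,p}$ with compact support in $\Gamma$. From \eqref{eq-bregman} we see that $0\leq\mathcal B_g(f,t\beta)=o(|t|)$, so $p\langle\Lambda_gf,\beta\rangle$ is the derivative of $E_g(f+t\beta)$ at $t=0$. Therefore
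\begin{equation}\label{eq-data}
\mathcal B_g(f,\beta)=\mathcal B_{\tilde g}(f,\beta)
\end{equation}
whenever $f$ and $\beta$ have compact support in $\Gamma$.

Fix an open arc $\Gamma_1\Subset\Gamma$ and a function $a\in C_c^\infty(\Gamma;[0,1))$ with $\{a>0\}=\Gamma_1$. Using an exterior collar $\Gamma\times[0,1)$, we attach to both surfaces the set
\begin{equation*}
X=\{(s,t):s\in\Gamma_1,\ 0<t\leq a(s)\},
\end{equation*}
with the Euclidean metric. This gives smooth surfaces $M'=M\cup X$ and $\tilde M'=\tilde M\cup X$ that contain $\Gamma_1$ in their interiors. Let $S$ be the double of $M'$, with reflection $x\mapsto x^*$, and extend $g$ to $S$ so that the reflection is an isometry. The reflection is then antiholomorphic.

Fix a Euclidean disc $O$, with center $y_0$, whose closure lies in the interior of $X$. Let $\mathcal G$ be a Green function of the compact Riemann surface $S$. That is, $\mathcal G$ is symmetric and $\Delta\mathcal G(\cdot,y)=2\pi(\delta_y-dA)$, where $\Delta=d*d$ and $dA$ is a smooth area form of total mass one. For $y\in O\setminus\{y_0\}$ let
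\begin{equation}
G_y=\mathcal G(\cdot,y)+\mathcal G(\cdot,y^*)-\mathcal G(\cdot,y_0)-\mathcal G(\cdot,y_0^*).
\end{equation}
Up to a constant, this is the only function that is harmonic on $S$ apart from singularities $\log|z|$ at $y,y^*$ and $-\log|z|$ at $y_0,y_0^*$.

\begin{prop}\label{prop-construction}
Let $y_1,\ldots,y_d\in O\setminus\{y_0\}$ be distinct, let $\nu_j>0$ with $\sum\nu_j=1$, and let $c\in\R$. There is $\tilde c\in\R$ such that the functions
\begin{equation*}
\rho=c+\frac q2\sum_j\nu_jG_{y_j},\qquad\tilde\rho=\tilde c+\frac q2\sum_j\nu_j\tilde G_{y_j}
\end{equation*}
agree on $O$. Moreover, there is a sequence of boundary values $f_N$, supported in $\bar\Gamma_1$, such that $du_{f_N}\to0$ in $L^p$ on compact subsets of $M\cap\{\rho<0\}$ and $|du_{f_N}|_g\to\infty$ in measure on $M\cap\{\rho>0\}$, and such that the same holds for $\tilde u_{f_N}$ and $\tilde\rho$ on $\tilde M$.
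\end{prop}
\begin{proof}
Let $D_N\subset O$ be the closed disc of radius $1/N$ around $y_0$, and let $U_N$ be the interior of $M'$ with $D_N$ removed. Given a real trigonometric polynomial $P$ of degree at most $N$ on $\pr D_N$, let $u^P$ minimize the energy in $U_N$ with boundary values $P$ on $\pr D_N$ and $0$ on $\pr M'$.

The trace $f$ of $u^P$ on $\pr M$ is supported in $\bar\Gamma_1$. If we keep $u^P$ on $X\setminus D_N$ and use $\tilde u_f$ on $\tilde M$, we get a competitor on $\tilde U_N$ with the same energy. The roles of the two surfaces can be exchanged, so the two minima are equal and this competitor is the minimizer. Hence
\begin{equation}\label{eq-exterior}
u^P=\tilde u^P\quad\text{on }X\setminus D_N .
\end{equation}

\emph{Step 1: prescribing the zeros.} Let $\ell$ be the sum of the first Betti numbers of $U_N$ and $\tilde U_N$, which does not depend on $N$. For large $N$ choose distinct points $z_1,\ldots,z_{N-\ell}$, each within $1/N$ of one of $y_1,\ldots,y_d$, so that $\nu_jN+O(1)$ of them are near $y_j$. The form $|du^P|_g^{p-2}*du^P$ is closed and belongs to $L^q(U_N)$. Let $v^P$ be its primitive with $v^P(z_1)=0$ on a fixed simply connected open subset of $O\setminus D_N$ that contains all the $z_i$.

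Consider the numbers $u^P(z_i)$, $v^P(z_i)$, together with the $\ell$ periods of the above form and of its analogue on $\tilde U_N$. These are $2N-\ell$ odd functions of $P$. They are continuous, because $P\mapsto u^P$ is continuous into $W^{1,p}$ by uniform convexity, periods can be computed by averaging over parallel loops, and point values are controlled by the interior H\"older estimates. The space of polynomials has dimension $2N+1$, so by the Borsuk--Ulam theorem all these functions vanish at some $P\neq0$.

We obtain nonconstant pairs $F_N=(u_N,v_N)\in W^{1,p}(U_N)\times W^{1,q}(U_N)$ and $\tilde F_N$, which we normalize to vanish at $z_1$. By \eqref{eq-exterior} they agree on $O\setminus D_N$, so both vanish at all the $z_i$.

\emph{Step 2: the valence.} Let $0\leq\chi\in C_c^\infty(\R^2)$, and put
\begin{equation*}
\chi_1(w_1)=\int_\R\chi(w_1,t)\dd t,\qquad\chi_2(w)=\int_{-\infty}^{w_2}\chi(w_1,t)\dd t-\frac12\chi_1(w_1).
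\end{equation*}
Then $|\chi_2|\leq\chi_1/2$. Suppose $u,v$ are smooth on $\bar U_N$, with $u=P$ on $\pr D_N$ and $u=0$ on $\pr M'$. By Stokes' theorem,
\begin{equation*}
\int_{U_N}\chi(u,v)\,du\wedge dv=-\int_{\pr U_N}\chi_2(u,v)\,du\leq\frac12\int_{\pr D_N}\chi_1(P)\,|dP|\leq N\int_{\R^2}\chi,
\end{equation*}
since a nonconstant $P$ takes each value at most $2N$ times. By approximation in $W^{1,p}\times W^{1,q}$, the pair $F_N$ has valence at most $N$ on $U_N$.

Set $u_N(x^*)=-u_N(x)$ and $v_N(x^*)=v_N(x)$. As $u_N$ vanishes on $\pr M'$ and the reflection reverses the sign of $*$, this extends $F_N$ to a pair of valence at most $2N$ on $V_N=S\setminus(D_N\cup D_N^*)$. It vanishes at the $2N-2\ell$ points $z_i$, $z_i^*$. By Proposition \ref{prop-zeros} it has at most $2\ell$ further zeros, including any excess multiplicity at these points. The same is true of $\tilde F_N$.

\emph{Step 3: the limit.} Pass to a subsequence along which the further zeros converge. Let $Z$ consist of their limits and of the points $y_j,y_j^*$, $0\leq j\leq d$, and define $\tilde Z$ in the same way. Choose a disc $B_0\Subset O\setminus(Z\cup\tilde Z)$ and apply a common dilation $\Theta_t$ to $F_N$ and $\tilde F_N$, so that $0$ is a median of $\rho_N=\tilde\rho_N$ on $B_0$.

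Proposition \ref{prop-limit} now applies on both surfaces. The limit of $\rho_N$ has logarithmic coefficient $q\nu_j/2$ at $y_j$ and $y_j^*$ for $j\geq1$. Its singularities at the other points of $Z\setminus\{y_0,y_0^*\}$ are removable. The limit is invariant under the reflection and its coefficients add up to zero, so the coefficient at $y_0$ and $y_0^*$ is $-q/2$. It therefore equals $\rho$ up to a constant. The dilation $\Theta_{Nt}$ adds $t$ to both $\rho_N$ and $\tilde\rho_N$, so we can arrange that $\rho_N\to\rho$. Likewise $\tilde\rho_N\to\tilde\rho$ for some $\tilde c$, and $\rho=\tilde\rho$ on $O$.

Let $f_N$ be the common trace of $u_N$ and $\tilde u_N$ on the boundaries of $M$ and $\tilde M$. Since $|du_N|_g=N\kappa_Ne^{N\rho_N}$, parts (i) and (iii) of Proposition \ref{prop-limit} show that $|du_N|_g\to\infty$ in measure on $M\cap\{\rho>0\}$.

If $K\subset M\cap\{\rho<0\}$ is compact, there is $c_1>0$ such that $\rho_N\leq-c_1$ on $K$ for large $N$. Near the points of $Z\cap K$ this follows from the maximum principle. The set $\{L_1\leq-c_1N\}$ has area $Ce^{-pc_1N}$, so the valence bound gives
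\begin{equation*}
\int_K|du_N|_g^p\dd V_g=\int_Kdu_N\wedge dv_N\leq CN^{p-1}e^{-pc_1N}\to0 .
\end{equation*}
The argument on $\tilde M$ is identical.
\end{proof}

The first assertion of Proposition \ref{prop-construction} determines the conformal structure. The recovery of a Riemann surface from locally known Green functions, or from an algebra of holomorphic functions, goes back to \cite{LaUh} and \cite{Be}. We give a short argument suited to our setting.

\begin{prop}\label{prop-conformal}
There is a unique biholomorphic map $\Phi:S\to\tilde S$ that is the identity on $O$. It satisfies $\Phi(M)=\tilde M$ and $\Phi|_{\Gamma_1}=Id$, and $\tilde G_y\circ\Phi-G_y$ is constant for each $y\in O\setminus\{y_0\}$.
\end{prop}
\begin{proof}
The meromorphic differential $\omega_y=2\pr G_y$ has simple poles with residue $1$ at $y,y^*$, simple poles with residue $-1$ at $y_0,y_0^*$, and no other poles. By Proposition \ref{prop-construction} with $d=1$, we have $\omega_y=\tilde\omega_y$ on $O$. Fix $y'\in O\setminus\{y_0\}$ and let $\mathcal K$ be the field generated over $\C$ by the functions $\omega_y/\omega_{y'}$. Restriction to $O$ identifies $\mathcal K$ with $\tilde{\mathcal K}$.

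We use the classical fact that compact Riemann surfaces and their nonconstant holomorphic maps correspond to finitely generated extensions of $\C$ of transcendence degree one and their embeddings (see \cite[Corollary I.6.12 and Appendix B]{Har}). It gives a compact Riemann surface $\Sigma$ with function field $\mathcal K$, and nonconstant holomorphic maps $\varpi:S\to\Sigma$, $\tilde\varpi:\tilde S\to\Sigma$ that induce the two embeddings of $\mathcal K$. Meromorphic functions separate the points of $\Sigma$, so $\varpi=\tilde\varpi$ on $O$.

Let $Y$ be the finite set of zeros and poles of $\omega_{y'}$. The map $y\mapsto\varpi(y^*)$ is antiholomorphic, so we can pick $y\in O$ with $\varpi(y)\notin\varpi(Y)$ and $\varpi(y)\neq\varpi(y^*)$. The function $\omega_y/\omega_{y'}$ factors through $\varpi$, has a simple pole at $y$, and has all its other poles in $Y\cup\{y^*\}$. Hence $\varpi$ is unramified at $y$, and its fiber through $y$ is $\{y\}$. So $\varpi$ has degree one. The same is true of $\tilde\varpi$, and we put $\Phi=\tilde\varpi^{-1}\circ\varpi$.

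By the identity theorem, $\Phi$ is unique, $\Phi=Id$ on $\bar X$, and $\Phi^*\tilde\omega_y=\omega_y$. The last identity shows that $\tilde G_y\circ\Phi-G_y$ is constant. Comparing residues, we also get $\Phi(y^*)=y^*$ for $y\in O$. Thus $\Phi$ commutes with the reflections on $O$, and therefore everywhere. It then maps the fixed set $\pr M'$ onto $\pr\tilde M'$, and $M'$ onto $\tilde M'$. Removing $X$ gives $\Phi(M)=\tilde M$.
\end{proof}

\begin{prop}\label{prop-sets}
Let $K_+,K_-\subset(M\setminus\pr M)\cup\Gamma_1$ be disjoint nonempty sets, each a finite disjoint union of closed topological discs. There are boundary values $f_N$, supported in $\bar\Gamma_1$, such that
\begin{equation*}
\begin{aligned}
&du_{f_N}\to0\text{ in }L^p(K_-),&&|du_{f_N}|_g\to\infty\text{ in measure on }K_+,\\
&d\tilde u_{f_N}\to0\text{ in }L^p(\Phi(K_-)),&&|d\tilde u_{f_N}|_{\tilde g}\to\infty\text{ in measure on }\Phi(K_+).
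\end{aligned}
\end{equation*}
\end{prop}
\begin{proof}
Let $K=K_+\cup K_-$ and let $\mathcal C\subset C(K)$ be the convex cone of finite sums $c+\sum c_jG_{y_j}$, with $c\in\R$, $c_j\geq0$, $y_j\in O\setminus\{y_0\}$. Let $\chi$ have compact support in the interior of $M'$, be smooth for the complex structure, and equal $\pm1$ near $K_\pm$. We claim that $\chi|_K$ lies in the closure of $\mathcal C$.

If not, the Hahn--Banach theorem gives a signed measure $\mu$ on $K$ that is nonnegative on $\mathcal C$ and satisfies $\int\chi\dd\mu<0$. Then $\mu(K)=0$, and the function
\begin{equation*}
\Pi(y)=\int_K\big(\mathcal G(x,y)+\mathcal G(x,y^*)\big)\dd\mu(x)
\end{equation*}
satisfies $\Delta\Pi=2\pi\mu$ in the interior of $M'$ and $\Pi\geq\Pi(y_0)$ on $O$. The complement of $K$ in the interior of $M'$ is connected and contains $O$, so $\Pi$ is constant there. As $\Delta\chi$ is supported in this set, $2\pi\int\chi\dd\mu=\int\Pi\,\Delta\chi=0$, a contradiction.

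Hence some $\rho\in\mathcal C$ is positive on $K_+$ and negative on $K_-$. A positive multiple of it has the form required in Proposition \ref{prop-construction}, and the corresponding $\tilde\rho$ satisfies $\tilde\rho\circ\Phi=\rho$ by Proposition \ref{prop-conformal}.
\end{proof}

\section{Proof of Theorem \ref{thm-main-2}}\label{sec_surface}

The map $\Phi$ is quasiconformal in smooth charts, and $\Phi^*\tilde g=\lambda^2g$ almost everywhere, for a positive function $\lambda$. We will show that $\lambda\geq1$.

Almost every interior point $x_0\in M$ has the following properties: it is a Lebesgue point of $g$, its image is a Lebesgue point of $\tilde g$, and $\Phi$ is differentiable at $x_0$, with $\Phi^*\tilde g=\lambda^2g$ there. Fix such a point and write $\lambda=\lambda(x_0)$. Take an embedded arc that runs from $\Gamma_1$ to $\Gamma_1$ through $x_0$. Thickening it, we obtain a smoothly embedded band
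\begin{equation*}
\{(s,t):|s|\leq1,\ |t|\leq3\}\subset M,
\end{equation*}
whose ends $s=\pm1$ lie in $\Gamma_1$ and whose other points are interior. We can arrange that $x_0=(0,0)$ and $g(x_0)=I$. Near $\Phi(x_0)$ we choose smooth coordinates $(\tilde s,\tilde t)$ such that
\begin{equation}\label{eq-diff}
\Phi(s,t)=\lambda\cdot(s,t)+o(|s|+|t|).
\end{equation}
Then $\tilde g(0)=I$, and $\Phi^{-1}$ has the corresponding expansion.

Fix a small $\eps>0$ and let $\delta\to0$. Below, $o(1)$ refers to this limit, and $C$ is independent of $\eps$ and $\delta$. In the band, let $w(s)=\eps\delta+\max(|s|-\delta,0)$ and
\begin{equation}
T=\{|t|\leq w(s)\},\qquad K_+=\left\{w(s)+\eps^2\delta\leq|t|\leq\tfrac32\right\}.
\end{equation}
Thus $T$ is a gap between the two components of $K_+$. Its neck $T\cap\{|s|\leq\delta\}$ is a rectangle of area $4\eps\delta^2$.

\paragraph{The case $p>2$:} Let $K_-=T\cup\{2\leq t\leq3\}$ and take $f_N$ from Proposition \ref{prop-sets}. Define a Lipschitz function $h$ on $M$ by
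\begin{equation*}
h=\frac12+\frac t{2w(s)}\ \text{ on }T,\qquad h=\min(1,3-t)\ \text{ for }w(s)\leq t\leq3,
\end{equation*}
and $h=0$ elsewhere. Its trace $\beta$ is supported in $\Gamma_1$, and $dh=0$ off $K_-$. We have $|\nabla h|=1/(2\eps\delta)$ in the neck and $|\nabla h|\leq C/w$ in the rest of $T$. By \eqref{eq-bregman} and \eqref{eq-b},
\begin{multline}\label{eq-upper-1}
\limsup_{N\to\infty}\mathcal B_g(f_N,\beta)\leq\int_M|dh|_g^p\dd V_g
\leq(1+o(1))\frac{4\eps\delta^2}{(2\eps\delta)^p}+C(\eps\delta)^{2-p}+C\\
\leq(1+C\eps+o(1))\,\eps^{1-p}(2\delta)^{2-p}.
\end{multline}

Let $\tilde h_N$ be the minimizer in the formula for $\mathcal B_{\tilde g}(f_N,\beta)$. For $p>2$ we have $b(\xi,\eta)\geq c_p(|\eta|^p+|\xi|^{p-2}|\eta|^2)$. By \eqref{eq-data} and \eqref{eq-upper-1}, the sequence $\tilde h_N$ is then bounded in $W^{1,p}(\tilde M)$, and $d\tilde h_N\to0$ in measure on $\Phi(K_+)$. Let $\tilde h$ be the weak limit of a subsequence. It is continuous, its trace is $\beta$, and $d\tilde h=0$ almost everywhere on $\Phi(K_+)$. So it is constant on each of the two components of $\Phi(K_+)$, and its boundary values show that the constants are $0$ and $1$. By \eqref{eq-b}, \eqref{eq-data}, and weak lower semicontinuity,
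\begin{equation}\label{eq-I}
\mathcal I:=\int_{\Phi(K_-)}|d\tilde h|_{\tilde g}^p\dd V_{\tilde g}+c_p\int_{\tilde M\setminus\Phi(K_-)}|d\tilde h|_{\tilde g}^p\dd V_{\tilde g}\leq\limsup_{N\to\infty}\mathcal B_g(f_N,\beta).
\end{equation}

Consider the rectangle $Q=\{|\tilde s|\leq(1-\eps)\lambda\delta,\ |\tilde t|\leq(1+2\eps)\lambda\eps\delta\}$. By \eqref{eq-diff}, for small $\delta$ its top and bottom sides lie in different components of $\Phi(K_+)$, and its part $|\tilde t|\leq(1-\eps)\lambda\eps\delta$ lies in $\Phi(T)$. We integrate along vertical segments and use H\"older's inequality, together with the fact that $0$ is a Lebesgue point of $\tilde g$. This gives
\begin{equation*}
2(1-\eps)\lambda\delta\leq\int_Q|\nabla\tilde h|\dd\tilde s\dd\tilde t\leq\mathcal I^{1/p}\left((1+C\eps+o(1))\,4\eps\lambda^2\delta^2\right)^{1/q}.
\end{equation*}
Hence $\mathcal I\geq(1-C\eps-o(1))\,\eps^{1-p}(2\lambda\delta)^{2-p}$. We compare this with \eqref{eq-upper-1} and \eqref{eq-I}, and let $\delta\to0$ and then $\eps\to0$. The result is $\lambda^{2-p}\leq1$, that is, $\lambda\geq1$.

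\paragraph{The case $p<2$:} Let $K_-=T$ and take $f_N$ from Proposition \ref{prop-sets}. This time we build the test function on $\tilde M$. Let
\begin{equation*}
T_1=\{|t|\leq w(s)+\eps^2\delta\},\qquad T_2=\{|t|<w(s)+2\eps^2\delta\}.
\end{equation*}
On the relatively open set $\Phi(T_2)$, consider the function whose value at $\Phi(s,t)$ is $0$ for $s\leq-\delta$, is $1$ for $s\geq\delta$, and for $|s|\leq\delta$ is the truncation to $[0,1]$ of
\begin{equation*}
\frac12+\frac{\tilde s}{2(1-\eps)\lambda\delta}.
\end{equation*}
By \eqref{eq-diff}, for small $\delta$ these definitions agree near $s=\pm\delta$, so the function is locally Lipschitz. Multiply it by a smooth cutoff that has compact support in $\Phi(T_2)$ and equals $1$ near $\Phi(T_1)$. We get a Lipschitz function $\tilde h$ on $\tilde M$, whose trace $\beta$ is supported in $\Gamma_1$.

For $p<2$ we have $b(\xi,\eta)\leq C|\eta|^p$, and $b(\xi,\eta)\to0$ when $|\xi|\to\infty$ with $\eta$ bounded. The integral of $b(d\tilde u_{f_N},d\tilde h)$ over $\Phi(K_+)$ therefore tends to zero. Off $\Phi(K_+)$, the form $d\tilde h$ is supported in $\Phi(T_1\cap\{|s|\leq\delta\})$. By \eqref{eq-diff}, this set has area at most $(1+C\eps)4\eps\lambda^2\delta^2$, and its part outside $\Phi(T)$ has area at most $C\eps^2\delta^2$. Using \eqref{eq-b} on $\Phi(T)$, we obtain
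\begin{equation}\label{eq-upper-2}
\limsup_{N\to\infty}\mathcal B_{\tilde g}(f_N,\beta)\leq(1+C\eps+o(1))\,\eps(2\lambda\delta)^{2-p}.
\end{equation}

Any $h\in W^{1,p}(M)$ with trace $\beta$ equals $0$ on one end of $T$ and $1$ on the other. We integrate $dh$ along the curves $t=rw(s)$ and average over $r\in(-1,1)$. Since $q>2$, H\"older's inequality gives
\begin{multline*}
1\leq\int_T|\nabla h|\frac{\sqrt{1+w'(s)^2}}{2w(s)}\dd s\dd t\\
\leq\left(\int_T|dh|_g^p\dd V_g\right)^{1/p}\left((1+o(1))\frac{4\eps\delta^2}{(2\eps\delta)^q}+C(\eps\delta)^{2-q}\right)^{1/q}.
\end{multline*}
Thus $\int_T|dh|_g^p\dd V_g\geq(1-C\eps-o(1))\,\eps(2\delta)^{2-p}$, uniformly in $h$. As $b\geq0$ and $du_{f_N}\to0$ in $L^p(T)$, it follows from \eqref{eq-b} that
\begin{equation}\label{eq-lower-2}
\liminf_{N\to\infty}\mathcal B_g(f_N,\beta)\geq(1-C\eps-o(1))\,\eps(2\delta)^{2-p}.
\end{equation}
We combine \eqref{eq-data}, \eqref{eq-upper-2}, and \eqref{eq-lower-2}, and let $\delta\to0$ and then $\eps\to0$. This gives $\lambda^{2-p}\geq1$, so again $\lambda\geq1$.

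\paragraph{Conclusion:} Exchanging the two surfaces replaces $\Phi$ by $\Phi^{-1}$, so we also have $\lambda\leq1$ almost everywhere. Therefore $\Phi^*\tilde g=g$. The maps $\Phi$ and $\Phi^{-1}$ are continuous Sobolev maps with bounded differentials, so they are Lipschitz.

It remains to see that $\Phi$ fixes all of $\Gamma$. Let $\Phi_2$ be the map obtained from a larger arc $\Gamma_2\Subset\Gamma$. Then $\Phi_2^{-1}\circ\Phi$ is an orientation preserving bi-Lipschitz isometry of $(M,g)$, and it extends by reflection to a holomorphic automorphism of the double of $M$. It fixes $\Gamma_1$ pointwise, so it is the identity. Hence $\Phi=Id$ on $\Gamma_2$, and $\Gamma_2$ was arbitrary. \qed

\section{Proof of Theorem \ref{thm-main-1}}\label{sec_plane}

Apply Theorem \ref{thm-main-2} with $M=\tilde M=\bar\dom$, $g=\gamma^{2/(2-p)}|dx|^2$, and $\tilde g=\tilde\gamma^{2/(2-p)}|dx|^2$. Both metrics induce the standard complex structure on $\dom$, so the map $\Phi$ constructed above is holomorphic in $\dom$ in the usual sense. The function $\Phi(z)-z$ is continuous on $\bar\dom$ and vanishes on the smooth arc $\Gamma$. Its extension by zero across $\Gamma$ is holomorphic by Morera's theorem, so it vanishes identically. Thus $\Phi=Id$ and $g=\tilde g$, which means that $\gamma=\tilde\gamma$ almost everywhere. \qed

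\end{document}
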